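\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tc}{\tau_{\mathrm{cov}}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\tr}{Tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{{\bf On the tails of the cover time for the 2D torus}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\tc$ be the cover time of the 2D torus of side length $n$. We prove that
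$\log\P(\sqrt{\tc/2n^2}\leq\sqrt{2/\pi}\,s)\sim-c_*n^2s^{-1/2}e^{-2s}$ for a constant $c_*>0$, in the whole range between linear time and the window of typical fluctuations. We also find the logarithmic asymptotics of the whole upper tail, and we determine the expected cover time up to $o(n^2\log n)$. These results sharpen a theorem of Ding (2012), the large deviation estimate of Comets, Gallesco, Popov and Vachkovskaia (2013), and the limit law of Zhou (2026).
\end{abstract}

\section{Introduction}

Let $\tc$ be the time needed by a continuous-time simple random walk, with total jump rate $1$, to visit all vertices of the torus $\Z_n^2$. Ding \cite{Ding12} proved that $\sqrt{\tc/2n^2}=\sqrt{2/\pi}\log n+O(\log\log n)$ with high probability. The typical behavior is now fully understood. Put
$$a(n)=\tfrac2\pi\log n\,(2\log n-\log\log n)\,,\qquad b(n)=\tfrac2\pi n^2\log n\,,\qquad Y_n=\frac{\tc-n^2a(n)}{b(n)}\,.$$
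Zhou \cite{Zhou26} recently showed that $Y_n$ converges in law to a random variable $Y$. We describe the distribution of $\tc$ outside this window. Our main result concerns the lower tail.

\begin{theorem}\label{thm-lower}
There is a constant $c_*\in(0,\infty)$ such that, whenever $s\to\infty$ and $n^2s^{-1/2}e^{-2s}\to\infty$,
$$\log\P\Big(\sqrt{\tc/2n^2}\leq\sqrt{2/\pi}\;s\Big)=-(c_*+o(1))\,n^2s^{-1/2}e^{-2s}\,.$$
\end{theorem}

The second hypothesis says exactly that the time in question lies below the window of the limit law. The next theorem treats the other side of the window.

\begin{theorem}\label{thm-upper}
Whenever $n\to\infty$ and $y\to\infty$, we have $\log\P(Y_n>y)=-(1+o(1))y$. Furthermore, $\E e^{\lambda Y_n}\to\E e^{\lambda Y}<\infty$ for every $\lambda<1$. In particular all moments of $Y_n$ converge, and
$$\E\tc=\tfrac2\pi n^2\log n\,\big(2\log n-\log\log n+\E Y+o(1)\big)\,.$$
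\end{theorem}

\noindent{\bf Remarks.} (1) On the scale studied in \cite{Ding12}, Theorem~\ref{thm-lower} gives for every $\beta>1/4$
$$\P\Big(\sqrt{\tc/2n^2}\leq\sqrt{2/\pi}(\log n-\beta\log\log n)\Big)=\exp\big(-(c_*+o(1))(\log n)^{2\beta-1/2}\big)\,.$$
(2) On the scale of large deviations, it gives for every $\gamma\in(0,1)$
\begin{equation}\label{eq-ld}
\P\big(\tc\leq\gamma\tfrac4\pi n^2\log^2n\big)=\exp\Big(-(c_*+o(1))\,\gamma^{-1/4}\,\frac{n^{2(1-\sqrt\gamma)}}{\sqrt{\log n}}\Big)\,.
\end{equation}
(3) Since $s$ may grow arbitrarily slowly, we also obtain the asymptotics, as $A\to\infty$, of the exponential cost of covering in time $An^2$.
(4) The proof shows that $c_*=2e^{-1-\Lambda_*/2}$, where $\Lambda_*=\lim_{\theta\to\infty}\Lambda(\theta)$ and
\begin{equation}\label{eq-Lambda}
M(\theta)=\E e^{-\theta Y}\,,\qquad\Lambda(\theta)=\theta^{-1}\log M(\theta)-2\log\theta\,.
\end{equation}
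We do not know $c_*$ in closed form.
(5) Theorem~\ref{thm-lower} is proved for the discrete-time walk as well. Our method uses the symmetries of the torus, and we do not treat the wired box of \cite{Ding12}.

\medskip
The limit law is an input to our proof. Its precise statement is as follows.

\begin{theorem}\cite{Zhou26}\label{thm-zhou}
In both discrete and continuous time, $Y_n$ converges in law to a variable $Y$ with $\P(Y\leq y)=\E\exp(-\kappa Ze^{-y})$. Here $\kappa>0$ is a constant, and $Z\in(0,\infty)$ is the total mass of the critical Gaussian multiplicative chaos of the zero-average Gaussian free field on the unit torus.
\end{theorem}

We use no property of multiplicative chaos, and in fact we obtain one. Because Theorem~\ref{thm-lower} holds up to the edge of the window, it implies $\log\P(Y\leq-y)\sim-c_*e^{y/2}$. By de Bruijn's Tauberian theorem, $\log\P(Z\leq\varepsilon)\sim-c_*^2/(4\kappa\varepsilon)$ as $\varepsilon\to0$. For earlier small deviation bounds on the chaos of zero-average fields, see \cite{BOW24}.

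\subsection{Related works}

The leading order of $\tc$ was found by Dembo, Peres, Rosen and Zeitouni \cite{DPRZ04}, and Bramson and Zeitouni \cite{BZ09} conjectured tightness. After \cite{Ding12}, the second order term was identified by Belius and Kistler \cite{BK17} for Brownian motion and by Abe \cite{Abe21} for the walk. Louidor and Saglietti \cite{LS24,LS26} proved tightness and a limit law for wired planar domains. On the torus, limit laws are due to Zhou \cite{Zhou26} and, for Brownian motion, to Dembo, Rosen and Zeitouni \cite{DRZ26}.

Less was known about the tails. The closest result is that of Comets, Gallesco, Popov and Vachkovskaia \cite{CGPV13}, who showed that the probability in \eqref{eq-ld} is $\exp(-n^{2(1-\sqrt\gamma)+o(1)})$. Benjamini, Gurel-Gurevich and Morris \cite{BGM13} proved that covering a bounded-degree graph in linear time is exponentially unlikely. Collin and Popov \cite{CP26} recently bounded deviation probabilities for independent excursions in a disk, where the lower tail is much heavier than on the torus.

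\subsection{A brief discussion}

Suppose that the walk is given time $n^2a(\ell)$ with $\ell\ll n$. Per vertex, this is the time needed to cover a torus of side $\ell$. It is natural to expect a bounded cost for each of the $(n/\ell)^2$ boxes of that size. To prove this, the boxes must be decoupled with an error that is $o(1)$ per box on average. The difficulty is that the walk crosses each box about $\log^2\ell$ times and is conditioned on a very rare event.

We study the Laplace transform $\E e^{-\mu\tc}$, which is the probability that a killed walk covers the torus. We replace the killed walk by those loops of a massive loop soup that meet a coarse grid. This model is reflection positive. The chessboard estimate \cite{FILS78} bounds a large torus from above by small tori, and the log-convexity of traces of transfer operators bounds it from below. On the small tori, Theorem~\ref{thm-zhou} applies. Reflection positivity for loop soups is known \cite{LeJan11,LeJan26}. We derive the form we need from the random walk representation of \cite{BFS82}.

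It then remains to go back from the loops to a single path. The walk collects all large loops by loop-erasure, as in Wilson's algorithm \cite{Wilson96}. It cannot afford to collect all small loops. However, the near-equality of our two bounds shows that very few small loops are needed, and these are collected one at a time.

The upper tail is a separate and shorter argument. It combines a barrier estimate in the manner of Bramson \cite{Bramson78} with the comparison between unvisited points and zeros of the free field used in \cite{LS24,Zhou26}.

\subsection{Preliminaries}

The letters $c,C$ denote positive absolute constants which may change from line to line. Distances are in the sup-norm, and $B(x,r)$ is the box of radius $r$ around $x$. We write $\tau_x$ for the hitting time of $x$ and $\tc(D)$ for the cover time of a set $D$.

\smallskip
\noindent{\bf Random walk estimates.} A torus $V$ is \emph{near-square of side $n$} if one side has length $n$ and the other has length $n$ or $n+2$. We use standard heat kernel and hitting estimates freely; see \cite{LL10}. In particular, the spectral gap is of order $n^{-2}$, and the zero-average Green function satisfies
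\begin{equation}\label{eq-green}
\g(x,y)=\tfrac2\pi\log\tfrac{n}{1+|x-y|}+O(1)\,.
\end{equation}
By Matthews' bound \cite{Matthews88}, $\E\tc\leq2n^2\log^2n$ for large $n$.

\begin{lemma}\label{lem-point}
Let $V$ be near-square of large side $n$, and let $x,z\in V$.
\begin{enumerate}[(a)]
\item There is $\lambda_0=(1+O(1/\log n))/b(n)$ such that, in continuous time, $\P_z(\tau_x>t)\leq Ce^{-\lambda_0t}$ for all $t$. If $|x-z|\geq n^{3/4}$, then also $\P_z(\tau_x>t)\geq\frac12e^{-\lambda_0t}$.
\item Let $|y|\leq\log n$ and $l\geq1$. The discrete-time walk from $z$ visits $x$ at most $l$ times in its first $n^2a(n)+yb(n)$ steps with probability at most $Cn^{-2}(\log n)e^{-y+C\sqrt l}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the transition matrix and let $\lambda_i$ run over the nonzero eigenvalues of $I-P$. For $\beta\in(0,\infty]$, the lowest eigenvalue $\lambda$ of the rank-one perturbation $I-P+\beta\one_x$ satisfies
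$$\frac1{|V|\lambda}=\frac1\beta+\frac1{|V|}\sum_i\frac1{\lambda_i-\lambda}=\frac1\beta+\frac2\pi\log n+O(1)\,.$$
Indeed, the first identity gives $\lambda\leq C/b(n)$, and the second then follows from \eqref{eq-green} and $\sum\lambda_i^{-2}\leq Cn^4$. At time $n^2$ the law of the walk is at most $C$ times the uniform law. Hence the time $L_t(x)$ spent at $x$ satisfies $\E_ze^{-\beta L_t(x)}\leq Ce^{-\lambda t}$.

Taking $\beta=\infty$ gives the upper bound in (a). The eigenfunction is then $\phi=\g(x,x)-\g(x,\cdot)+O(1)$, and $\P_z(\tau_x>t)\geq e^{-\lambda t}\phi(z)/\max\phi$ gives the lower bound. For (b), take $\beta=l^{-1/2}$ and $t=n^2a(n)+yb(n)-n^2$. Given the event in (b) for the embedded walk, we have $L_t(x)\leq2l$ with probability at least $1/4$. So the event has probability at most $Ce^{2\beta l-\lambda t}$, as required.
\end{proof}

\begin{lemma}\label{lem-limit}
Let $V$ be near-square of side $n$ and let $|V\setminus D|\leq n^2/\log^5n$. Then $(\tc(D)-n^2a(n))/b(n)$ converges in law to $Y$, in discrete or continuous time and for any starting points.
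\end{lemma}
\begin{proof}
The two clocks differ by $O(n\log n)$ in probability, so we use continuous time. By Lemma~\ref{lem-point}, a given set of size at most $n^2/\log^5n$ is covered by time $n^2a(n)-b(n)\log\log n$ with high probability. It therefore suffices to prove the claim for one choice of $D$ and one starting point. For square tori this is Theorem~\ref{thm-zhou}.

Otherwise, view $V$ as $\Z_n^2$ with two columns inserted along a seam, and put $r=n^{0.9}$. We couple the walks on the two tori, keeping their vertical coordinates equal. The horizontal coordinates have the same increments until the walk on $\Z_n^2$ has hit the seam and then reached distance $r$ from it. They now differ by at most $2$. We run them independently until they meet, and then repeat. In each round, they meet before either has moved by $r/2$, except with probability $O(r^{-1}\log n)$. The expected number of rounds up to time $n^2\log^3n$ is $O(r^{-2}n^2\log^3n)$. So with high probability the two walks agree until that time on the set $D$ of vertices at distance more than $2r$ from the seam.
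\end{proof}

\noindent{\bf Loop soups.} Fix $\mu>0$. The \emph{killed walk} is the discrete-time walk that survives each step with probability $e^{-\mu}$. A path $\omega$ with $|\omega|$ steps has weight $w(\omega)=(e^{-\mu}/4)^{|\omega|}$, and $G_O(x,y)$ is the total weight of the paths from $x$ to $y$ inside $O$. The loop measure $\nu$ gives mass $w(\omega)/|\omega|$ to each rooted loop with $|\omega|\geq1$ and then forgets the root. We write $\cL$ for the Poisson process of loops with intensity $\nu/2$. For a family $\mathcal A$ of loops, $|\mathcal A|$ is its total number of steps. We need two standard facts; see \cite[Ch.~9]{LL10} and \cite{LeJan11}.
\begin{enumerate}
\item[(L1)] The loops in $O$ through $x$ have $\nu$-mass $\log G_O(x,x)$. At intensity $\alpha\nu$, they visit $x$ exactly $j$ times with probability $\binom{j+\alpha-1}{j}r^j(1-r)^\alpha$, where $r=1-1/G_O(x,x)$. Given $j$, their excursions from $x$ form an i.i.d.\ sample with law proportional to $w$.
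\item[(L2)] Run the killed walk until it dies or hits a set $A$. Condition on which of the two happens and on the loop-erasure $(\gamma_0,\gamma_1,\dots)$. Then the pieces erased at the different $\gamma_i$ are independent. The excursions in the piece at $\gamma_i$ are distributed as those of the loops, at intensity $\nu$, that contain $\gamma_i$ and avoid $A\cup\{\gamma_0,\dots,\gamma_{i-1}\}$.
\end{enumerate}

\section{Loop soups on a grid}\label{sec-grid}

In Sections~\ref{sec-grid}--\ref{sec-lower} time is discrete unless we say otherwise. We use a large integer $N$ and a real $\theta\geq2$, and we set
$$u=\log N\,,\qquad\mu=\frac{\pi\theta}{8N^2u}\,,\qquad T_N=(2N)^2a(2N)\,.$$
Thus $\mu T_N=\theta(2u-\log u+O(1))$. All estimates are for large $N$. The threshold for $N$ and the terms $o(1)$ are uniform in the size of the torus and in $\theta$ in a compact set.

A \emph{grid} $\Gamma$ in a rectangular torus $V$ is a union of at least two vertical and at least two horizontal lattice lines, with all gaps between consecutive lines in $\{1,N,N+1\}$. It is \emph{regular} if no gap equals $1$. The closed rectangles between consecutive lines are the \emph{cells}. A cell is \emph{thin} if it has a side of length $1$.

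Cut the loops of $\cL$ that meet $\Gamma$ at all their visits to $\Gamma$. Each resulting excursion lies in exactly one cell, unless it is a single step along a line. We assign each excursion to its cell, using a fair coin in the exceptional case. For a cell $Q$ and $x\in Q$, let $L_Q(x)$ be half the number of steps to or from $x$ made by the excursions assigned to $Q$. A \emph{weight} $f_Q$ is a bounded nonnegative function of $L_Q$. Let $W$ be the $\nu$-mass of the non-contractible loops in $V$. For a random variable or event $F$, define
$$\cZ(F)=e^{W/2}\,\E F\,.$$

\subsection{Reflection positivity}

\begin{lemma}\label{lem-rep}
Let $(\xi_x)_{x\in\Gamma}$ be independent standard Gaussian variables. Then
$$\cZ\Big(\prod_Qf_Q\Big)=\E\prod_Q\Phi_Q(\xi|_{\partial Q})\,,$$
where the real function $\Phi_Q$ is determined by $Q$ and $f_Q$ alone, in a way that commutes with translations and reflections.
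\end{lemma}
\begin{proof}
Let $w_Q(e)$ be $w(e)$ times the probability that the excursion $e$ is assigned to $Q$. Let $e^-,e^+$ be its endpoints. For a function $0\leq\chi(e,Q)\leq1$ that is invariant under reversal of $e$, let $P^\chi(x,y)$ be the sum of $w_Q(e)\chi(e,Q)$ over all $Q$ and all $e$ from $x$ to $y$. This matrix is symmetric and its row sums are at most $e^{-\mu}$. By the exponential formula for Poisson processes, the product of $\chi$ over all excursions of the soup has expectation
$$\frac{\det(I-P^1)^{1/2}}{\det(I-P^\chi)^{1/2}}=e^{-\frac12\nu(\text{loops meeting }\Gamma)}\;\E\exp\Big(\tfrac12\sum_{x,y}P^\chi(x,y)\xi_x\xi_y\Big)\,.$$
Every non-contractible loop meets $\Gamma$. Contractible loops lift to $\Z^2$, so their mass per vertex does not depend on the torus. Subtracting the loops in the interiors of the cells gives $\nu(\text{loops meeting }\Gamma)=W+\sum_QW_Q$, where $W_Q$ depends only on the side lengths of $Q$. Comparing coefficients in the power series in $\chi$ now proves the lemma, with
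$$\Phi_Q(\xi)=e^{-W_Q/2}\sum_{r\geq0}\frac1{r!}\sum_{e_1,\dots,e_r}f_Q(e_1,\dots,e_r)\prod_{i=1}^r\tfrac12w_Q(e_i)\xi_{e_i^-}\xi_{e_i^+}\,.$$
All sums and integrals converge absolutely because $\|P^1\|<1$.
\end{proof}

For a cell $Q$ that is not thin, let $\widehat Q$ be the torus made of four mirror images of $Q$. Let $\|f_Q\|^4$ be the value of $\cZ$ on $\widehat Q$ for the product of the four mirror images of $f_Q$.

\begin{lemma}\label{lem-chess}
For a regular grid, $\cZ(\prod_Qf_Q)\leq\prod_Q\|f_Q\|$.
\end{lemma}
\begin{proof}
Multiply the $\Phi_Q$ in one column of cells, and integrate out the variables that are not on its two vertical sides. This gives the kernel of an operator on the Gaussian $L^2$ space of a vertical line. If $\mathsf T_1,\dots,\mathsf T_r$ are the operators of the columns, then $r\geq2$ and
$$\cZ\Big(\prod_Qf_Q\Big)=\tr(\mathsf T_1\cdots\mathsf T_r)\leq\prod_i\big(\tr\mathsf T_i\mathsf T_i^*\big)^{1/2}\,.$$
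By Lemma~\ref{lem-rep}, $\tr\mathsf T_i\mathsf T_i^*$ is the (finite) value of $\cZ$ on the torus made of the $i$-th column and its mirror image. Now apply the same argument to the rows of that torus.
\end{proof}

For a bound in the other direction we need positive operators. Thin cells are introduced to provide them when the side of the torus is odd. Fix $d\in\{2N,2N+1\}$. A \emph{block} is an interval of length $d$ or $d+1$. A block of length $2j$ is divided into gaps $(j,j)$, and a block of length $2j+1$ into gaps $(j,1,j)$.

For a nonzero pair $v=(v_1,v_2)$ of nonnegative integers, form a cycle from $v_1$ blocks of length $d$ followed by $v_2$ blocks of length $d+1$. Put $|v|=v_1+v_2$ and $\one=(1,1)$. The product of the cycles for $v$ and $v'$ is a torus $V_{v,v'}$ with a grid $\Gamma$. Replacing each $(j,1,j)$ by $(j,j+1)$ gives a regular grid $\Gamma'\subset\Gamma$. When a torus is given with a regular grid, we set $\Gamma'=\Gamma$.

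\begin{lemma}\label{lem-convex}
Let $f_Q=1$ on thin cells. On the other cells, let $f_Q$ be a weight that is determined by the side lengths of $Q$ and is invariant under the horizontal and vertical reflections of $Q$. Let $g\in\mathbb R$, and put $F(v,v')=\log\cZ(\prod_Qf_Q)-g|v||v'|$, computed on $V_{v,v'}$. If $F\leq0$ everywhere, then
$$F(v,v')\geq4|v||v'|\,F(\one,\one)\,.$$
\end{lemma}
\begin{proof}
Fix $v'$. The operator $\mathsf T$ of a column that is not thin is self-adjoint and Hilbert--Schmidt. The operator $\mathsf S$ of a thin column has a kernel of the form $h(\xi)h(\xi')\exp(\frac14e^{-\mu}\xi\cdot\xi')$, which is positive semidefinite. It is square integrable because $e^{-\mu}<1$. The operators $\mathsf A,\mathsf B$ of the two kinds of blocks have the form $\mathsf T^2$ or $\mathsf{TST}$, so they are positive and of trace class.

Let $(\alpha_i,\phi_i)$ and $(\beta_j,\phi_j')$ be their positive eigenvalues and unit eigenvectors. By H\"older's inequality, the function
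$$\widetilde F(s)=\log\sum_{i,j}\alpha_i^{s_1}\beta_j^{s_2}\langle\phi_i,\phi'_j\rangle^2-g(s_1+s_2)|v'|$$
is convex. Since $\cZ(\prod f_Q)=\tr\mathsf A^{v_1}\mathsf B^{v_2}$, we have $\widetilde F(v)\leq F(v,v')\leq0$ for all $v$, and $\widetilde F(\one)=F(\one,v')$. By convexity, $\widetilde F\leq0$ on $\{s\in\mathbb R_+^2:s_1+s_2\geq1\}$. We can write $\one=\lambda v+(1-\lambda)s$ with $\lambda=1/(2|v|)$ and $s$ in this set. Hence $F(\one,v')\leq F(v,v')/(2|v|)$. In the same way, $F(\one,\one)\leq F(\one,v')/(2|v'|)$.
\end{proof}

\subsection{Big and small loops}

Let $\cB$ consist of the loops of $\cL$ that meet $\Gamma'$ and have diameter greater than $N/4$. Let $\cS$ consist of all other loops of $\cL$ that meet $\Gamma$. These two families are independent. Put
$$q=u^{-1/5}\,,\qquad r_0=Ne^{-u^{3/4}}\,,\qquad l_0=u^{5/4}\,.$$

\begin{lemma}\label{lem-small}
\begin{enumerate}[(a)]
\item A vertex at distance at least $r_0$ from $\Gamma$ is visited by $\cS$ with probability at most $q$.
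\item Any vertex is visited at least $l_0$ times by $\cS$ with probability at most $q$.
\item There is an absolute constant $A_0$ such that the loops of $\cS$ meeting a given cell of $\Gamma'$ have more than $A_0\theta N^2u$ steps in total with probability at most $e^{-100\theta u}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A loop of $\cS$ through $x$ lies in $B(x,N/4)$ or in the interior of the cell of $\Gamma'$ containing $x$. Both are planar sets of diameter at most $N+1$. By (L1), the mass of such loops that reach distance $r_0$ from $x$ is at most $\log\frac{\log N+O(1)}{\log r_0+O(1)}=O(u^{-1/4})$. This gives (a). By (L1) again, the probability in (b) is at most $2e^{-cl_0/u}$.

In (c), the loops of length $t$ have mass at most $CN^2t^{-2}e^{-2ct/N^2}$. So the total number of steps $\Sigma$ satisfies $\E e^{c\Sigma/N^2}\leq e^{Cu}$, and Markov's inequality applies.
\end{proof}

We next count the small loops that are needed to cover a set $D$. Order the vertices by running through the cells of $\Gamma'$ row by row. Let $x_1$ be the first vertex of $D$ missed by $\cB$, and reveal the loops of $\cS$ through $x_1$. Let $x_2$ be the first vertex of $D$ missed by $\cB$ and by the revealed loops, and continue in this way. Let $J(D)$ be the number of steps of this \emph{exploration}, with $J(D)=\infty$ if some $x_i$ lies on no loop of $\cS$. Thus $J(D)=0$ means that $\cB$ covers $D$.

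\section{Random walk and loop soup}

In this section $V$ is near-square of side $n=kN$, where $k\geq2$ is real. Put $G=G_V(o,o)$ and $\chi=2\theta k^4u$. By Jensen's inequality,
\begin{equation}\label{eq-jensen}
\E e^{-\mu(\tc\vee T)}\geq e^{-\chi}\qquad\mbox{for }T\leq2n^2\log^2n\,.
\end{equation}
We also have
\begin{equation}\label{eq-GW}
G\leq Cu\,,\qquad\min_xG_V(x,o)\geq\frac{cu}{\theta k^2}e^{-k^2}\,,\qquad\frac{cu}{\theta k^2}\leq e^W\leq Cu\,.
\end{equation}
The first two bounds follow from $p_t\leq C(t^{-1}+n^{-2})$, and from $p_t+p_{t+1}\geq cn^{-2}$ for $t\geq n^2$. For the third, write $W=|V|\sum_tt^{-1}e^{-\mu t}(p_t^V(o,o)-p_t^{\Z^2}(o,o))$. The terms with $t\leq n^2$ sum to $O(1)$ by the Gaussian bound. For the others, the spectral expansion of $p_t^V$ gives $W=\log_+(1/\mu n^2)+O(1)$.

\subsection{From the walk to the soup}

The counts $L_Q$ are defined for a walk started on $\Gamma$ in the same way as for loops.

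\begin{lemma}\label{lem-walk-soup}
Let $o\in\Gamma$ and let $\cE$ be an increasing event of the counts $(L_Q)$. Let $\tau$ be a stopping time for the walk $X$ and its coins, such that $X[0,t]$ satisfies $\cE$ whenever $t\geq\tau$ and $X_t=o$. If $\E_oe^{-\mu\tau}\geq e^{-\chi}$, then
$$\E_oe^{-\mu\tau}\leq\theta^Ce^{Ck^2}\cZ(\cE)\,.$$
\end{lemma}
\begin{proof}
Let $\sigma_j$ be the time of the $j$-th return to $o$, and put $e_j=\E_o(e^{-\mu\sigma_j};\sigma_j\geq\tau)$. Keeping only the loops through $o$, we get from (L1) that $\P(\cE)\geq c\sum_j(G(j+1))^{-1/2}e_j$. By the strong Markov property,
$$\sum_je_j=\E_o\big(e^{-\mu\tau}G_V(X_\tau,o)\big)\geq\frac{cu}{\theta k^2}e^{-k^2}\,\E_oe^{-\mu\tau}\,.$$
Since $e_j\leq e^{-j/G}$, the terms with $j>3G\chi$ contribute less than half of this sum. For the other terms, $G(j+1)\leq C\theta k^4u^3$. Multiply by $e^{W/2}$ and use \eqref{eq-GW}; the powers of $u$ cancel.
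\end{proof}

\subsection{From the soup to the walk}

\begin{prop}\label{prop-soup-walk}
Let $D\subset V$ and $0\leq T\leq2n^2\log^2n$. Let $0\leq J_0\leq k^2$ be an integer, with $J_0=0$ if $k<10$. Define
$$\cE=\{J(D)\leq J_0\,,\ |\cB|\geq T\}\,,\qquad\Xi=u^{2J_0}\max_o\E_oe^{-\mu(\tc(D)\vee T)}\,.$$
Then $\cZ(\cE)\leq u\,\theta^Ce^{Ck^2}\Xi$. Furthermore, for $0<\delta\leq1$,
$$\cZ\big(\cE\cap\{|\cL|\geq\delta n^2u^2\}\big)\leq\delta^{-2}\theta^Ce^{Ck^2}\Xi\,.$$
\end{prop}
\begin{proof}
Let $j_o$ be the number of visits of $\cL$ to $o$. Let $\P^o$ be the law of $\cL$ reweighted by a function of $j_o$, so that $j_o$ has the law in (L1) with $\alpha=1$. Then $d\P/d\P^o\leq\sqrt{G/(j_o+1)}$. We will show that
\begin{equation}\label{eq-collect}
\P^o(\cE)\leq\theta^Ce^{Ck^2}\Xi\qquad\mbox{for all }o\in V\,.
\end{equation}
The first claim then follows from \eqref{eq-GW}. For the second, put $j^-=\delta u^2/4$ and $j^+=3G\chi$. If $|\cL|\geq\delta n^2u^2$, then $\sum_oj_o\one\{j_o\geq j^-\}\geq\delta n^2u^2/2$. Also $\E(j_o;j_o>j^+)\leq e^{-2\chi}$ by (L1). Therefore
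$$\P\big(\cE\cap\{|\cL|\geq\delta n^2u^2\}\big)\leq\frac C{\delta u^2}\Big(j^+\sqrt{G/j^-}\,\max_o\P^o(\cE)+e^{-2\chi}\Big)\,,$$
and we conclude by \eqref{eq-jensen} and \eqref{eq-GW}.

To prove \eqref{eq-collect}, we observe a walk from $o$ in three stages. Each stage may succeed or fail. Along the way we construct a soup with law $\P^o$ from the loops of the walk. Put $\rho=N/1000$.

\smallskip
\noindent{\bf Stage 1.} Run the killed walk until it dies, after $\zeta$ steps. The stage succeeds if the endpoint is at distance at least $\rho$ from $o$, which has probability at least $c$. Let $A$ be the initial arc of the loop-erasure, from $o$ to distance $\rho$. By (L2), the walk has traversed a soup of intensity $\nu$ of the loops meeting $A$. The walk now continues with a new independent killing clock, and the later stages fail if it dies.

\smallskip
\noindent{\bf Stage 2.} Take a square mesh of spacing between $\rho$ and $2\rho$. Cover the part of the mesh outside $B(o,10\rho)$ by $O(k)$ overlapping straight segments of length at most $n/2$. For each segment in turn, the walk makes a \emph{pass}. It is first given $CkN^2$ steps to come within $\rho/100$ of one end of the segment, and from there it is run until it hits $A$. The pass succeeds if the walk arrives in time, survives, and the loop-erasure of this run follows the whole segment within distance $\rho/20$.

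Given the past, a pass succeeds with probability at least $e^{-Ck}$. Indeed, extend the segment to a simple polygonal curve of length $O(n)$, with distinct parts at least $\rho/10$ apart, which ends by winding twice around $o$ inside $B(o,\rho)$. With probability at least $e^{-Ck}$, the walk reaches the start of this curve, follows it within distance $\rho/100$ in $O(kN^2)$ steps, and survives. It then hits $A$, and its loop-erasure also follows the segment.

If all passes succeed, then every component of the complement of the loop-erasures has diameter at most $100\rho<N/4$. So every loop of diameter greater than $N/4$ meets $A$ or one of these loop-erasures. Success does not depend on the erased loops. We assign each loop that avoids $A$ to the first loop-erasure that it meets, apply (L2), and thin the intensity from $\nu$ to $\nu/2$. For the loops through $o$ we use (L1) and do not thin. Thus, given success, we can sample $\cB$ and all loops through $o$ with their law under $\P^o$, so that the walk has visited each vertex at least as often as these loops do.

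\smallskip
\noindent{\bf Stage 3.} We carry out at most $J_0$ steps of the exploration of $D$. At step $i$, the walk at its current position $x$ is given $CN(N+|x-x_i|)$ steps to hit $x_i$. It does so and survives with probability at least $cu^{-1}e^{-C|x-x_i|/N}$. It is then run until it dies or leaves $B(x_i,2N)$. By (L1), the part before its last visit to $x_i$ is a soup of intensity $\nu$ of the loops through $x_i$ in this box. By thinning, it supplies the loops of $\cS$ through $x_i$ that have not yet been sampled. The part after the last visit is independent of these loops, and survives with probability at least $1/2$. By the choice of the order, the total distance to be travelled is at most $CN(k^2+J_0)$.

\smallskip
Let $\mathcal A$ be the event that all stages succeed and the sampled soup satisfies $\cE$. We have shown that $\P(\mathcal A)\geq e^{-Ck^2}u^{-2J_0}\P^o(\cE)$. Let $\sigma$ be the duration of Stages 2 and 3. On $\mathcal A$, we have $\tau:=\tc(D)\vee T\leq\zeta+\sigma$.

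The time $\sigma$ is a sum of at most $Ck^2$ hitting times and bounded times. Each has mean at most $Ck^2n^2$ from any starting point, since $A$ is connected and has diameter at least $\rho$. Hence $\P(\sigma>s)\leq2^{Ck^2}e^{-cs/k^2n^2}\leq e^{-\chi}$ for $s=C\chi k^2n^2$. Summing over the values $t$ of $\zeta$, we obtain
$$\P(\mathcal A,\sigma\leq s)\leq\E_o\sum_{t\geq(\tau-s)_+}(1-e^{-\mu})e^{-\mu t}e^{-\mu(\tau-t)_+}\leq(2+\mu s)\,\E_oe^{-\mu\tau}\,.$$
Since $\mu s\leq C\theta^2k^8$, this and \eqref{eq-jensen} give \eqref{eq-collect}.
\end{proof}

\section{The lower tail}\label{sec-lower}

Recall \eqref{eq-Lambda}, and put $\Delta(\theta)=\theta|\Lambda(4\theta)-\Lambda(\theta)|+\log\theta$. We will deduce Theorem~\ref{thm-lower} from the following estimate, which is uniform in the number of blocks.

\begin{prop}\label{prop-main}
We have $M(\theta)<\infty$. Let $n=v_1d+v_2(d+1)$ and $m=|v|$. For large $N$, the cover time of $\Z_n^2$ satisfies
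$$-C\Delta(\theta)\leq\frac1{m^2}\log\E e^{-\mu\tc}+\mu T_N-\log M(\theta)\leq C\log\theta\,,$$
where the lower bound is claimed for $m\geq5$.
\end{prop}

\subsection{Proof for the upper bound}

Let $Q$ be a cell with sides in $\{N,N+1\}$. Let $h_Q$ be the indicator that all interior vertices of $Q$ are visited. Let $D_Q$ be the set of vertices of $Q$ at distance at least $N/u^{10}$ from $\partial Q$. We first work on the torus $\widehat Q$, where $k\leq3$, and we write $D$ for the union of the four copies of $D_Q$. By Lemma~\ref{lem-limit},
\begin{equation}\label{eq-cell-limit}
\mu(\tc(D)-T_N)\to\theta Y\quad\mbox{in law}\,.
\end{equation}
We begin with a crude bound.

\begin{lemma}\label{lem-crude}
There is an absolute constant $c_0\in(0,1)$ such that $\|h_Q\|^4\leq N^{-c_0}$.
\end{lemma}
\begin{proof}
Choose a set $D_1$ of at least $cN$ vertices, at mutual distances at least $\sqrt N$ and at distance more than $N/4$ from the grid. The loops of $\cS$ do not reach $D_1$. So Proposition~\ref{prop-soup-walk} gives $\|h_Q\|^4\leq u\theta^C\max_o\E_oe^{-\mu\tc(D_1)}$.

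Let $x\ne y$ be in $D_1$. Since $\mu$ is smaller than the spectral gap, the Fourier expansion gives $G-G_V(x,y)\geq c(\g(y,y)-\g(x,y))\geq cu$. Hence $\E_xe^{-\mu\tau_y}=G_V(x,y)/G\leq f$ for an absolute constant $f<1$.

We now follow \cite{Matthews88}. Order $D_1$ uniformly at random, and let $g_i$ be the Laplace transform at $\mu$ of the time needed to cover the first $i$ points. Independently of this time, the $i$-th point is the last of them to be visited with probability $1/i$. Thus $g_i/i\leq f\,(g_{i-1}-(1-1/i)g_i)$ for $i\geq2$, that is, $g_i\leq\frac i{i-1+1/f}g_{i-1}$. It follows that $g_{|D_1|}\leq CN^{-c}$.
\end{proof}

Let $c_0u/2\leq\mu T\leq\mu T_N$ and $D'\in\{D,\emptyset\}$. We claim that
\begin{equation}\label{eq-cell}
\cZ\big(\cB\cup\cS\mbox{ covers }D',\ |\cB|+|\cS|\geq T\big)\leq\theta^C\max_o\E_o\min\big\{e^{-\mu\tc(D')},C_\theta e^{-\mu T}\big\}+o(e^{-\mu T})\,,
\end{equation}
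where $C_\theta$ denotes a locally bounded function of $\theta$. Indeed, put $T^-=T-4A_0\theta N^2u$. By Lemma~\ref{lem-small}, the left side is at most
$$\cZ(\cB\mbox{ covers }D',\,|\cB|\geq T^-)+q\,\cZ(|\cB|\geq T^-)+C\sqrt u\,e^{-100\theta u}\,.$$
Apply Proposition~\ref{prop-soup-walk} to the first two terms, with $J_0=0$ and $\delta=c/\theta$. Since $e^{-\mu T^-}=C_\theta e^{-\mu T}$, this proves \eqref{eq-cell}.

Convergence in law does not by itself control a Laplace transform. We obtain the missing uniform integrability by induction on the scale.

\begin{lemma}\label{lem-hard}
We have $M(\theta)<\infty$ and $\|h_Q\|^4\leq\theta^CM(\theta)e^{-\mu T_N}$.
\end{lemma}
\begin{proof}
Let $z_N=e^{\mu T_N}\max_Q\|h_Q\|^4$. Put $N'=\lfloor N/2\rfloor$, and let $\mu'=(4+O(1/u))\mu$ be the killing rate for $(N',\theta)$. Note that $\mu'T_{N'}=\mu T_N+O(\theta)$.

The $\cZ$-mass of a configuration of loops meeting $\Gamma$ is a product of three factors. These are a constant, $e^{-\mu(|\cB|+|\cS|)}$, and $e^{-\frac12\nu(\text{contractible loops meeting }\Gamma)}$. The last one increases with $\mu$. So on $\{|\cB|+|\cS|<T\}$, the mass at rate $\mu$ is at most $e^{(\mu'-\mu)T}$ times the mass at rate $\mu'$. Now halve all gaps of the grid of $\widehat Q$. This only adds loops, and it produces $16$ cells with sides in $\{N',N'+1\}$. By Lemma~\ref{lem-chess}, the contribution of $\{|\cB|+|\cS|<T\}$ to $\|h_Q\|^4$ is therefore at most
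$$e^{(\mu'-\mu)T}\big(z_{N'}e^{-\mu'T_{N'}}\big)^4\,.$$
Take $T=T_N-\mu^{-1}\log x$ and add \eqref{eq-cell}. For $1\leq x\leq N^{-c_0/2}e^{\mu T_N}$, we get
\begin{equation}\label{eq-recursion}
z_N\leq\theta^C\max_o\E_o\min\big\{e^{-\mu(\tc(D)-T_N)},C_\theta x\big\}+o(1)x+C_\theta x^{-3}z_{N'}^4\,.
\end{equation}

Choose $K=K(\theta)\geq1$ with $C_\theta K^{-3}\leq1/4$. By Lemma~\ref{lem-crude}, we may take $x=K(1+z_{N'})$. By the tightness in \eqref{eq-cell-limit}, for any $\varepsilon>0$ the first term in \eqref{eq-recursion} is at most $C_{\theta,\varepsilon}+\varepsilon x$. Hence $z_N\leq C_\theta'+\frac12z_{N'}$ for large $N$, and so $z_N$ is bounded.

Lemma~\ref{lem-walk-soup}, \eqref{eq-jensen} and Fatou's lemma now show that $M(\theta)<\infty$. Finally, use \eqref{eq-recursion} with a fixed $x$ so large that the last term is at most $M(\theta)$. By \eqref{eq-cell-limit}, the expectation in the first term is at most $M(\theta)+o(1)$.
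\end{proof}

We return to $\Z_n^2=V_{v,v}$ and use the regular grid $\Gamma'$, which has $4m^2$ cells. Here $2m\leq k\leq3m$. By \eqref{eq-jensen} and Lemmas~\ref{lem-walk-soup}, \ref{lem-chess} and \ref{lem-hard},
$$\E e^{-\mu\tc}\leq\theta^Ce^{Cm^2}\cZ\Big(\prod_Qh_Q\Big)\leq\big(\theta^CM(\theta)e^{-\mu T_N}\big)^{m^2}\,.$$
This is the upper bound in Proposition~\ref{prop-main}.

\subsection{Proof for the lower bound}

We work on $V_{v,v'}$ with the grid $\Gamma$. Let $A_1$ be a constant depending on $\theta$, to be chosen in Lemma~\ref{lem-seed}. A cell $Q$ that is not thin is called \emph{good} if
\begin{enumerate}[(i)]
\item $L_Q(x)>0$ for all $x\in Q$;
\item $L_Q(x)\geq l_0$ for all $x\in Q$ within distance $r_0$ of $\partial Q$;
\item $\sum_{x\in D_Q}L_Q(x)\geq T_N/4-A_1N^2u$.
\end{enumerate}
Let $\cG$ be the event that all such cells are good. Every vertex lies in a cell that is not thin, so $\cB\cup\cS$ covers the torus on $\cG$. Conditions (ii) and (iii) make it expensive to rely on small loops.

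\begin{lemma}\label{lem-few}
There is an absolute constant $C_0$ such that, with $g=\log M(\theta)+C_0\log\theta-\mu T_N$,
$$\cZ\big(\cG\cap\{J(V)\geq j\}\big)\leq q^{j/2}e^{g|v||v'|}\qquad\mbox{for all }v,v'\mbox{ and all integers }j\geq0\,.$$
\end{lemma}
\begin{proof}
Condition on $\cB$. On $\cG$, the loops revealed at step $i$ of the exploration must visit $x_i$. If $x_i$ is within distance $r_0$ of $\Gamma$, they must do so at least $l_0$ times, because no other loop of $\cB\cup\cS$ visits $x_i$. The unrevealed loops are dominated by an independent copy of $\cS$. So Lemma~\ref{lem-small} gives
\begin{equation}\label{eq-few-1}
\P(\cG,\,J(V)\geq j\mid\cB)\leq q^j\,.
\end{equation}

Put $T_1=T_N/4-(A_1+A_0\theta)N^2u$. For a cell $Q$ of $\Gamma'$, define the increasing weight
$$\psi_Q=\big(\one\{D_Q\mbox{ is covered}\}+q^{1/18}\big)\,\one\{D_Q\mbox{ receives at least }T_1\mbox{ visits}\}+e^{-5\theta u}\,.$$
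If $\cB$ misses a vertex of $D_Q$, then $\cG$ requires $\cS$ to visit it. If $\cB$ makes fewer than $T_1$ visits to $D_Q$, then by (iii) $\cG$ requires the event of Lemma~\ref{lem-small}(c). So $\cG$ imposes a condition on the loops of $\cS$ meeting $Q$, and its probability is at most $\psi_Q(\cB)^{18}$. These conditions are independent for pairwise disjoint cells, and the cells split into nine classes of pairwise disjoint ones. Hence $\P(\cG\mid\cB)\leq\prod_Q\psi_Q(\cB)^2$.

Take the geometric mean of this bound and \eqref{eq-few-1}. All loops of $\cB$ meet $\Gamma'$, so Lemma~\ref{lem-chess} for $\Gamma'$ yields
$$\cZ\big(\cG\cap\{J(V)\geq j\}\big)\leq q^{j/2}\prod_Q\|\psi_Q\|\,.$$
On $\widehat Q$, the product of the four copies of $\psi_Q$ is at most
$$\big(\one\{D\mbox{ is covered}\}+15q^{1/18}\big)\one\{|\cB|+|\cS|\geq4T_1\}+Ce^{-5\theta u}\,.$$
Since $\mu(T_N-4T_1)$ does not depend on $N$, \eqref{eq-cell} and \eqref{eq-cell-limit} give $\|\psi_Q\|^4\leq\theta^{C_0}M(\theta)e^{-\mu T_N}$ for large $N$. Only the threshold for $N$ depends on $A_1$. There are $4|v||v'|$ cells, so the lemma follows.
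\end{proof}

\begin{lemma}\label{lem-seed}
If $A_1$ is large enough, then $\log\cZ(\cG)\geq4g-C\Delta(\theta)$ on $V_{\one,\one}$.
\end{lemma}
\begin{proof}
This torus is a square of side $n=2d+1=4N+O(1)$. By Theorem~\ref{thm-zhou}, $\mu(\tc-4T_N)$ converges in law to $4\theta(Y+4\log2)$. Choose $y$ such that $\E e^{-4\theta(Y\vee(-y))}\geq\frac34M(4\theta)$, and put $T'=\lfloor n^2a(n)-yb(n)\rfloor$. Consider the walk from a vertex $o\in\Gamma$ up to time $T'$.

There are $O(N^2e^{-u^{3/4}})$ vertices within distance $r_0$ of $\Gamma$, and $\sqrt{l_0}=u^{5/8}$. By Lemma~\ref{lem-point}(b), with high probability each of them is visited more than $100l_0$ times. Each step out of $x\in Q$ is assigned to $Q$ with probability at least $1/4$, independently of the earlier steps. Since $N^2e^{-cl_0}\to0$, condition (ii) holds in all cells with high probability.

The number of visits to $D_Q$ has mean $T_N/4+O((1+|y|)N^2u)$. Its variance is $O(T'N^2)=O(N^4u^2)$ by the spectral gap. So for any $\varepsilon>0$ we can choose $A_1$ such that (iii) holds in all $16$ cells with probability at least $1-\varepsilon$.

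Let $\tau=\tc\vee T'$ if (ii) and (iii) hold in all cells at time $T'$, and let $\tau=\infty$ otherwise. The variable $e^{-\mu(\tc\vee T'-4T_N)}$ is bounded uniformly in $N$ and $\varepsilon$. Taking $\varepsilon$ small, we get
$$\E_oe^{-\mu\tau}\geq\tfrac12M(4\theta)\,2^{-16\theta}e^{-4\mu T_N}\,.$$
Now apply Lemma~\ref{lem-walk-soup}, and note that $\log M(4\theta)-16\theta\log2-4\log M(\theta)=4\theta(\Lambda(4\theta)-\Lambda(\theta))$.
\end{proof}

Lemma~\ref{lem-few} with $j=0$ verifies the hypothesis of Lemma~\ref{lem-convex}. Together with Lemma~\ref{lem-seed}, this shows that on $\Z_n^2=V_{v,v}$
$$\cZ(\cG)\geq e^{m^2(g-C_1\Delta(\theta))}$$
for an absolute constant $C_1$. Set $J_0=\lfloor10(C_1\Delta(\theta)m^2+1)/\log u\rfloor$, which is at most $k^2$ for large $N$. Lemma~\ref{lem-few} with $j=J_0+1$ gives $\cZ(\cG\cap\{J(V)\leq J_0\})\geq\frac12\cZ(\cG)$. By (iii), we have $|\cL|\geq n^2u^2$ on $\cG$. So Proposition~\ref{prop-soup-walk} with $D=V$, $T=0$ and $\delta=1$ yields
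$$\E e^{-\mu\tc}\geq\theta^{-C}e^{-Cm^2}u^{-2J_0}\cZ(\cG)\geq e^{m^2(g-C\Delta(\theta))}\,.$$
This completes the proof of Proposition~\ref{prop-main}.

\subsection{Proof of Theorem~\ref{thm-lower}}

Define $\ell$ by $a(\ell)=\frac4\pi s^2$. Then $s=\log\ell-\frac14\log\log\ell+o(1)$, so $\ell^2\sim s^{1/2}e^{2s}$. We must show that
\begin{equation}\label{eq-goal}
(\ell/n)^2\log\P(\tc\leq n^2a(\ell))\to-c_*\qquad\mbox{as }\ell\to\infty\mbox{ and }n/\ell\to\infty\,.
\end{equation}
Let $R(n,\ell)=(\ell/n)^2\log\E\exp\big(-(\tc-n^2a(\ell))/b(\ell)\big)$.

Fix $\theta_0>2$, and set $m=\lfloor n/(\ell\sqrt{\theta_0})\rfloor$, $d=\lfloor n/m\rfloor$ and $N=\lfloor d/2\rfloor$. Then $n$ is a sum of $m$ terms equal to $d$ or $d+1$. The choice $\mu=1/b(\ell)$ corresponds to $\theta\to\theta_0$. Also $m^2\sim n^2/(\theta_0\ell^2)$ and $(\ell/n)^2\mu(m^2T_N-n^2a(\ell))\to2\log\theta_0$. The function $M$ is finite and hence continuous. So Proposition~\ref{prop-main} gives
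\begin{equation}\label{eq-sandwich}
\Lambda(\theta_0)-\frac{C\Delta(\theta_0)}{\theta_0}\leq\liminf R(n,\ell)\leq\limsup R(n,\ell)\leq\Lambda(\theta_0)+\frac{C\log\theta_0}{\theta_0}\,.
\end{equation}
The same bounds hold in continuous time. Indeed, the Laplace transform at $\mu$ in continuous time equals the one at $\log(1+\mu)$ in discrete time, and $\mu^2n^2a(\ell)=o(n^2/\ell^2)$.

Next we show that $\Lambda$ has a finite limit. Apply the upper bound of Proposition~\ref{prop-main} with $n=2mN$ and fixed $m$ and $\theta$. Theorem~\ref{thm-zhou} and Fatou's lemma give
$$\Lambda(m^2\theta)\leq\Lambda(\theta)+C\theta^{-1}\log\theta\,.$$
Every large number has the form $m^2\theta$ with $\theta$ close to $\theta_0$. Hence $\limsup_{\theta\to\infty}\Lambda(\theta)\leq\Lambda(\theta_0)+C\theta_0^{-1}\log\theta_0$ for every $\theta_0$, and so $\Lambda_*=\lim\Lambda(\theta)$ exists in $[-\infty,\infty)$. It is finite, as we see by using the lower bound in \eqref{eq-sandwich} with $\theta_0=3$ and the upper bound with $\theta_0\to\infty$. It follows that $\Delta(\theta)/\theta\to0$, and \eqref{eq-sandwich} gives $R(n,\ell)\to\Lambda_*$.

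For $\lambda>0$, apply this with $\ell'$ in place of $\ell$, where $b(\ell')=b(\ell)/\lambda$. Since $\ell'\sim\ell/\sqrt\lambda$, the variable $S=(\ell/n)^2(n^2a(\ell)-\tc)/b(\ell)$ satisfies
$$(\ell/n)^2\log\E e^{\lambda(n/\ell)^2S}\to\Psi(\lambda):=\lambda\Lambda_*+2\lambda\log\lambda\,.$$
The function $\Psi$ is smooth and strictly convex. Its minimum is $-2\lambda_*$, attained at $\lambda_*=e^{-1-\Lambda_*/2}$. Markov's inequality gives $\limsup(\ell/n)^2\log\P(S\geq0)\leq-2\lambda_*$. Under the measure tilted by $e^{\lambda(n/\ell)^2S}$ with $\lambda>\lambda_*$, the variable $S$ converges in probability to $\Psi'(\lambda)>0$. Hence $\liminf(\ell/n)^2\log\P(S\geq0)\geq\Psi(\lambda)-\lambda\Psi'(\lambda)$. Letting $\lambda\downarrow\lambda_*$ proves \eqref{eq-goal} with $c_*=2\lambda_*$.\qed

\section{The upper tail}

In this section time is continuous, $V=\Z_n^2$ with $n$ large, and the walk starts at $o$. Let $L_s(x)$ be the time spent at $x$ up to time $s$, and let $\tau(t)=\inf\{s:L_s(o)>t\}$. Let $\eta$ be an independent centered Gaussian field whose covariance is the Green function of the walk killed at $o$. The generalized second Ray--Knight theorem \cite{EKMRS00} states that, as fields on $V$,
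\begin{equation}\label{eq-iso}
2L_{\tau(t)}+\eta^2\stackrel{law}{=}(\eta+\sqrt{2t})^2\,.
\end{equation}
We write $\langle f\rangle_Q$ for the average of $f$ over $Q$. The field $\varphi=\eta-\langle\eta\rangle_V$ has covariance $\g$.

\subsection{A barrier estimate}

\begin{lemma}\label{lem-barrier}
For $2\leq y\leq(\log\log n)^2$, we have $\P(Y_n>y)\leq Cy^2e^{-y}$.
\end{lemma}
\begin{proof}
Put $T=n^2a(n)+yb(n)$, $I=[T-b(n),T]$, $H=\sqrt{2T}/n$ and $K=\lceil\log_2n\rceil$.

\smallskip
\noindent{\bf Passing to the inverse local time.} Let $s\in I$ and $r=ne^{-\sqrt{\log n}}$. By Lemma~\ref{lem-point}(a) and time reversal, except with probability $Ce^{-\sqrt{\log n}}$, no vertex unvisited at time $s-n^2$ is within distance $r$ of $o$ or of $X_{s-n^2}$. A bridge of duration $n^2$ hits a given vertex at distance at least $r$ from both its ends with probability $o(1)$, since each half of it has bounded density with respect to a free walk. Hence $\P(\tc>s,X_s=o)\geq cn^{-2}(\P(Y_n>y)-Ce^{-y})$. Integrating over $s\in I$ gives
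\begin{equation}\label{eq-inverse}
\P(Y_n>y)\leq Ce^{-y}+\frac CK\int_0^\infty\P\big(\tau(t)\in I,\ \tc>\tau(t)\big)\,dt\,.
\end{equation}

\noindent{\bf Passing to the free field.} Halving both sides repeatedly, we get nested partitions $\mathcal Q_0,\dots,\mathcal Q_K$ of $V$. Here $\mathcal Q_j$ consists of at most $4^j$ rectangles with sides of order $2^{-j}n$, and $\mathcal Q_K$ consists of single vertices. Let $\varphi_j(x)$ be the average of $\varphi$ over the member of $\mathcal Q_j$ containing $x$. By \eqref{eq-green},
\begin{equation}\label{eq-cov}
\mathrm{Cov}(\varphi_i(x),\varphi_j(x))=\sigma^2(i\wedge j)+O(1)\,,\qquad\sigma^2=\tfrac2\pi\log2\,.
\end{equation}
For a large absolute constant $C_2$, set
$$w_j=C_2\big(y+\log(2+j\wedge(K-j))\big)\,,\qquad\beta_j=H(1-j/K)-w_j\,.$$

Condition on the walk, on the event in the integral in \eqref{eq-inverse}. There are two cases.
\begin{itemize}
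\item Some $Q\in\mathcal Q_j$ with $j\leq K/2$ has $\langle2L_{\tau(t)}\rangle_Q<\beta_j^2$. With probability at least $1/2$, both $\langle\eta^2\rangle_Q$ and $\langle\eta^2\rangle_V$ are at most $CK$.
\item There is no such $Q$. Choose an unvisited vertex $x$. With probability at least $c/\sqrt K$, we have $|\eta_x|\leq1$ and $\langle\eta^2\rangle_V\leq CK$.
\end{itemize}
In each case we obtain an event for the field $2L_{\tau(t)}+\eta^2$. By \eqref{eq-iso}, we may replace this field by $(\varphi+h)^2$, where $h=\sqrt{2t}+\langle\eta\rangle_V$. Both events include $\langle(\varphi+h)^2\rangle_V=H^2+O(K)$.

By Gaussian concentration, the following bounds hold for all $j$, $x$ and $Q\in\mathcal Q_j$, except with probability $n^{-5}$:
$$|\langle\eta\rangle_V|\leq CK\,,\qquad|\varphi_{j+1}(x)-\varphi_j(x)|\leq H/10\,,\qquad\langle(\varphi-\langle\varphi\rangle_Q)^2\rangle_Q\leq CK\,.$$
For the last bound, note that by \eqref{eq-green} the quadratic form has trace $O(K)$ and operator norm $O(1)$. The exceptional event contributes at most $1/n$ to the integral, since $t\leq C(K+|\langle\eta\rangle_V|)^2$ in both cases.

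Off the exceptional event, we have $|h|=H+O(1)$ and $dt\leq CK\,dh$. Moreover, the average of $(\varphi+h)^2$ over a member of $\mathcal Q_j$ is $(h+\varphi_j)^2+O(K)$. In the second case $h+\varphi_j(x)$ cannot change sign for $j\leq K/2$, because there $\beta_j\geq H/3$. By symmetry we may assume $h>0$. We conclude that
\begin{equation}\label{eq-two-events}
\P(Y_n>y)\leq Ce^{-y}+C\,\P(E_1)+C\sqrt K\,\P(E_2)\,,
\end{equation}
where, with $S_j(x)=\varphi_j(x)+Hj/K$,
\begin{align*}
E_1&=\{\exists x\ \exists j\leq K/2:\ S_j(x)\leq-w_j+C\}\,,\\
E_2&=\{\exists x:\ S_j(x)\geq-w_j-C\mbox{ for all }j\leq K/2\,,\mbox{ and }S_K(x)\leq C\}\,.
\end{align*}

\noindent{\bf The Gaussian computation.} Put $\lambda=H/(\sigma^2K)$. This is of order $1$, and
$$\lambda^2\sigma^2/2=\log4+(y-\log K+O(1))/K\,.$$
Fix $x$ and $j$, and tilt the measure by $e^{-\lambda\varphi_j(x)}$. By \eqref{eq-cov}, under the tilted law $\widetilde\P$ the variables $S_i=S_i(x)$ with $i\leq j$ have mean $O(1)$. Any event $B$ determined by them satisfies
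\begin{equation}\label{eq-tilt}
4^j\,\P(B)\leq CK^{j/K}e^{-yj/K}\,\widetilde\E(e^{\lambda S_j};B)\,.
\end{equation}
Since $K^{j/K}\leq1+j$, we get $\P(E_1)\leq C\sum_{j\leq K/2}(1+j)e^{-\lambda w_j}\leq Ce^{-y}$ when $C_2$ is large.

On $E_2$, let $j>K/2$ be the first index with $S_j<-w_j-C$, or $j=K$ if there is none. The density of $S_j$ is at most $C/\sqrt K$. We claim that
\begin{equation}\label{eq-ballot}
\widetilde\P\big(S_i\geq-w_i-C\mbox{ for all }i<j\ \big|\ S_j=-z\big)\leq C(w_j+|z|)^2/K\,.
\end{equation}
To see this, put $l_i=\log(2+i\wedge(j-i))$ and note that $w_i\leq w_j+C_2l_i$. The conditional means are $O(1+|z|)$. The conditional covariances differ by $O(1)$ from those of a Gaussian random walk bridge of length $j$. Add one common Gaussian variable of bounded variance to all coordinates of the bridge, so that its covariances dominate. Then add independent Gaussian variables of bounded variance to the $S_i$, so that the variances agree. With probability at least $1/2$, the $i$-th added variable is at least $-Cl_i$ for every $i$. So Slepian's inequality reduces \eqref{eq-ballot} to the standard ballot estimate: for $w\geq1$, the bridge stays above $-w-Cl_i$ with probability $O(w^2/j)$; see \cite{Bramson78,BDZ16}.

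Combining \eqref{eq-tilt} and \eqref{eq-ballot}, and summing over $j$ and over the members of $\mathcal Q_j$, we obtain
$$\sqrt K\,\P(E_2)\leq C\sum_{K/2<j<K}w_j^2e^{-\lambda w_j}+Cw_K^2e^{-y}\leq Cy^2e^{-y}\,.$$
In view of \eqref{eq-two-events}, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-upper}}

Lemma~\ref{lem-point}(a) and a union bound give $\P(Y_n>y)\leq C(\log n)e^{-(1-C/\log n)y}$ for all $y\geq0$. We use this for $y\geq(\log\log n)^2$, and Lemma~\ref{lem-barrier} for smaller $y$. This proves the upper bound on the tail.

By Theorem~\ref{thm-zhou}, some vertex is unvisited at time $n^2a(n)$ with probability at least $c$. By Lemma~\ref{lem-point}(a) and time reversal, with high probability no such vertex is within distance $n^{3/4}$ of the position of the walk. The Markov property and the lower bound in Lemma~\ref{lem-point}(a) now give $\P(Y_n>y)\geq ce^{-(1+C/\log n)y}$ for all $y\geq0$.

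The upper bound on the tail shows that $\limsup_n\E e^{\lambda Y_n}<\infty$ for $0\leq\lambda<1$. The upper bound in Proposition~\ref{prop-main}, with $m=1$ and $d=n$, shows the same for all $\lambda<0$; it passes to continuous time as in \eqref{eq-sandwich}. Hence, for each $\lambda<1$, the variables $e^{\lambda Y_n}$ with $n$ large are uniformly integrable. The remaining claims follow from Theorem~\ref{thm-zhou}.\qed

\end{document}
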